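\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{array}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Canonical models of neat locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14G35, 11F55, 32M15}


\keywords{Locally symmetric varieties, toroidal compactifications, Kodaira dimension, canonical models}

\begin{abstract}
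We prove that the quotient of a bounded symmetric domain by a neat irreducible arithmetic group is of general type if its dimension is at least $13$, or if the domain has genus at least $6$. The second case includes all neat orthogonal modular varieties of dimension at least $6$. When the quotient is not compact, we show that its canonical model is the perfect cone compactification.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a locally symmetric variety $Y=\Gamma\backslash\D$ is whether it is of general type. Tai \cite[Chapter IV]{AMRT} and Mumford \cite{Mum} showed that this becomes true when the arithmetic group $\Gamma$ is replaced by a sufficiently small subgroup of finite index, where the meaning of ``sufficiently small'' depends on $\Gamma$. One would like to replace this condition by the usual requirement that $\Gamma$ be neat. That is impossible in low dimensions, since the modular curve and the Siegel modular threefold of full level three are rational; see also Hirzebruch's ball quotient \cite{Hir}. The problem is whether such examples disappear in higher dimensions, for all domains and all neat groups at once.

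For complex balls the answer is known. Bakker and Tsimerman \cite{BT1} proved that neat ball quotients of dimension at least $4$ are of general type, and Memariansorkhabi and Yeung \cite{MY} recently showed that their toroidal compactifications have ample canonical class. In higher rank there are general type theorems for particular series of groups, including Siegel \cite{Tai}, Hilbert \cite{Tsu, BT2}, orthogonal \cite{GHS, Ma} and unitary \cite{HM} modular groups. Less is known about canonical models. The main result is due to Shepherd-Barron \cite{SB}. Building on Weissauer's work on theta functions \cite{Wei}, he determined the ample cone of the perfect cone compactification of $\mathcal{A}_g$, and showed that this compactification is the canonical model for $g\ge 12$.

Here we treat neat groups acting on arbitrary domains. We show in Theorem \ref{thm:canonical} and Corollary \ref{cor:dim} that $Y$ is of general type for every neat irreducible arithmetic group as soon as $\dim Y\ge 13$, or the genus of $\D$ is at least $6$. The latter condition holds for the domains attached to
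$$\mathrm{SO}(n,2),\ n\ge 6; \quad \mathrm{SU}(p,q),\ p+q\ge 6;\quad \mathrm{Sp}_{2g}(\mathbb{R}),\ g\ge 5;\quad \mathrm{SO}^*(2n),\ n\ge 4;\quad E_6,\ E_7.$$
In all these cases the canonical model of a noncompact $Y$ is its perfect cone compactification. We do not obtain the optimal bound on the dimension. The irreducible domains that we leave undecided are listed in Remark \ref{rem:open}.

The main step is Theorem \ref{thm:ample}. It says that $\lambda-\alpha\Delta$ is ample for $0<\alpha<\delta(\Gamma)/4\pi$, where $\lambda$ is the class of modular forms of weight one, $\Delta$ is the boundary, and $\delta(\Gamma)$ is defined by the Killing form on the unipotent elements of $\Gamma$. For balls, an estimate of this kind is proved in \cite{BT1} by modifying the invariant metric inside disjoint horoballs; see also \cite{HT} for volume estimates near the boundary. If the rational rank is at least two, the horoballs attached to the boundary divisors are never disjoint. However, those that meet belong to commuting unipotent elements. This lets us perform a K\"ahler cut, in the sense of \cite{Ler, BGL}, along all of them simultaneously. Positivity of the resulting metric comes from Kiselman's minimum principle \cite{Kis}.

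In \S\ref{sec:pre} we collect what we need about boundary components and nilpotent elements. The metric is constructed in \S\ref{sec:ample}. In \S\ref{sec:canonical} we bound $\delta(\Gamma)$ from below for neat groups and deduce the main results.

\section{Boundary components and nilpotent elements}\label{sec:pre}

\subsection{Siegel domains}
General references for this subsection are \cite[Chapter III]{AMRT}, \cite{Sat} and \cite{FK}. Let $\D$ be an irreducible bounded symmetric domain of rank $r$, let $G=\mathrm{Aut}(\D)^0$, and let $\g$ be its Lie algebra, with Killing form $B$. A point $z\in\D$ determines a Cartan involution $\theta_z$, a stabilizer $K_z$, and a central element $Z_z$ of $\mathrm{Lie}(K_z)$ which induces the complex structure at $z$.

Fix a base point $o$. There are commuting $\mathfrak{sl}_2$-triples $(E_j,H_j,E_j^-)$, $1\le j\le r$, such that $\theta_oE_j=-E_j^-$ and $Z_o-\frac12\sum_j(E_j-E_j^-)$ centralizes all of them. The $H_j$ span a maximal split abelian subalgebra. In the dual basis, the restricted roots are $\pm2e_j$, $\pm e_i\pm e_j$ and possibly $\pm e_j$. The root space of $2e_j$ is $\mathbb{R}E_j$, and the $E_j$ are conjugate to one another. Note that $Z_o$ is orthogonal to every root space except those of $\pm 2e_j$. The \textbf{genus} of $\D$ is $\gamma=\frac12B(E_j,E_j^-)$. It is the dual Coxeter number of $\g_{\mathbb{C}}$, and its values are given in Table \ref{tab}.

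\begin{table}[ht]
\caption{Irreducible bounded symmetric domains}\label{tab}
\renewcommand\arraystretch{1.4}
\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline
\text{group} & \mathrm{SU}(p,q) & \mathrm{SO}^*(2n) & \mathrm{Sp}_{2g}(\mathbb{R}) & \mathrm{SO}(n,2),\ n\ge3 & E_6 & E_7\\
\hline
\dim\D & pq & n(n-1)/2 & g(g+1)/2 & n & 16 & 27\\
\hline
\gamma & p+q & 2n-2 & g+1 & n & 12 & 18\\
\hline
\end{array}
\]
\end{table}

For $X,X'\in\g$ and $z\in\D$ we put
$$b(X,X')=-\frac{B(X,X')}{2\gamma},\qquad \|X\|_z^2=b(X,\theta_zX),\qquad h_X(z)=-\frac{B(X,Z_z)}{\gamma}.$$
Thus $b(E_j,-E_j^-)=\|E_j\|_o=h_{E_j}(o)=1$. On the upper half-plane, $h_{E_1}(x+iy)=1/y$.

For $1\le k\le r$, the eigenspaces of $H_1+\dots+H_k$ form a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$, which we call the \emph{$k$-th grading}. Every proper boundary component $F$ is conjugate to one whose stabilizer has Lie algebra $\g_0\oplus\g_1\oplus\g_2$ for some $k$. The space $U_F=\g_2$ is then a Euclidean Jordan algebra with Jordan frame $E_1,\dots,E_k$. We write $C_F$ for its open symmetric cone, and $\tr$ and $\det$ for its trace and determinant. When $k=r$ we write simply $C$ for the cone.

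The domain has a realization as a Siegel domain
$$\D=\{z=(u,v,\tau)\in (U_F\otimes\mathbb{C})\times\mathbb{C}^m\times F:\ \Phi_F(z)\in C_F\},\qquad \Phi_F(z)=\operatorname{Im}u-Q_\tau(v),$$
where $Q_\tau$ is a real quadratic map. For $X\in U_F\otimes\mathbb{C}$, the automorphism $e^X$ of the compact dual acts by $u\mapsto u+X$. We have
\begin{equation}\label{eq:h}
h_X(z)=\tr\big(\Phi_F(z)^{-1}X\big),\qquad X\in U_F.
\end{equation}
Indeed, the two sides agree at $o$ and are equivariant under the connected stabilizer of $F$, which is transitive on $\D$.

Give the canonical bundle of $\D$ an invariant metric. If $\eta$ is a nonzero vector in its fibre at $z$ and $X\in\g$, then the derivative of $\log\|e^{isX}\eta\|^2$ at $s=0$ is $\gamma h_X(z)$. To see this, note that both expressions are $K_z$-invariant linear forms in $X$, and that both equal $2\dim\D$ at $X=Z_z$. Now let $\omega_F=du\wedge dv\wedge d\tau$ and $\rho_F=-\gamma^{-1}\log\|\omega_F\|^2$. The function $\rho_F$ is a potential of a multiple of the Bergman metric, so it is plurisubharmonic, and it is invariant under $e^X$ for $X\in U_F$. By \eqref{eq:h},
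\begin{equation}\label{eq:rho}
\rho_F(e^{-iX}z)-\rho_F(z)=\log\det\Phi_F(z)-\log\det\big(\Phi_F(z)-X\big)
\end{equation}
whenever $X\in U_F$ and both points lie in $\D$.

\subsection{Positive nilpotent elements}
Consider the closed invariant convex cone
$$W=\{X\in\g:\ h_X\ge0\text{ on }\D\}.$$
We call an element of $\g$ \textbf{positive} if it is nilpotent and lies in $W$. Invariant cones and their nilpotent orbits are studied in \cite{Vin, HNO}. We include proofs of the few facts that we use.

\begin{lem}\label{lem:cone}
Let $X\in W$ be nonzero.
\begin{enumerate}
\item[(i)] We have $h_X>0$ everywhere.
\item[(ii)] In each of the gradings above, the lowest nonzero component of $X$ lies in $W$ and has even degree.
\end{enumerate}
Moreover, if $\mathfrak{n}$ is the sum of the root spaces of $e_i-e_j$ $(i<j)$, $e_j$ and $e_i+e_j$ $(i\le j)$, then $W\cap\mathfrak{n}=\overline{C}$. In particular, the positive elements are exactly the conjugates of elements of $\overline C$.
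\end{lem}
\begin{proof}
The average of $X$ over $K_z$ is a multiple of $Z_z$, and it vanishes if $h_X(z)=0$. In that case the nonnegative function $h_X$ has average zero on every $K_z$-orbit, which forces $X=0$. This proves (i).

If $H$ defines the grading and $X_j$ is the lowest component, then $X_j=\lim_{s\to\infty}e^{js}\Ad(e^{-sH})X\in W$. Since $\g_{\pm1}$ is orthogonal to $Z_o$, part (i) shows that $j$ is even.

In the $r$-th grading, $\mathfrak{n}\cap\g_0$ is also orthogonal to $Z_o$, so $W\cap\mathfrak{n}=W\cap\g_2$. This equals $\overline C$ by \eqref{eq:h} and the self-duality of $C$. Finally, every nilpotent element is conjugate into $\mathfrak n$.
\end{proof}

Let $\iota:\mathrm{SL}_2(\mathbb{R})^r\to G$ be the homomorphism defined by the triples $(E_j,H_j,E_j^-)$.

\begin{lem}\label{lem:pair}
Let $N,N'$ be positive.
\begin{enumerate}
\item[(i)] For all $z\in \D$ we have $\|N\|_z\le h_N(z)$ and $b(N,N')\le h_N(z)h_{N'}(z)$.
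\item[(ii)] There are $\mu_1,\dots,\mu_r\ge0$ with $\sum_j\mu_j=b(N,N')$, such that $\Ad(e^Ne^{N'})$ has the same characteristic polynomial as $\Ad(\iota(M_1,\dots,M_r))$, where $M_j=\left(\begin{smallmatrix}1-\mu_j&1\\-\mu_j&1\end{smallmatrix}\right)$. In particular, $b(N,N')\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $P$ be the parabolic subgroup attached to the $r$-th grading. It preserves $C$.

(i) We may take $z=o$. By the decomposition $G=K_oP$ and the spectral theorem in $\g_2$, the element $N$ is $K_o$-conjugate to some $\sum t_jE_j$ with $t_j\ge0$. Then $\|N\|_o^2=\sum t_j^2$ and $h_N(o)=\sum t_j$. The second inequality follows from the first by Cauchy--Schwarz.

(ii) The claim is clear for the pairs $(\sum E_j,-\sum\mu_jE_j^-)$. It is preserved under conjugation, and also under limits because the $\mu_j$ are bounded by $b(N,N')$. So it suffices to show that the conjugates of these pairs are dense among all pairs of positive elements.

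The group $P$ is conjugate to its opposite $\theta_oP$, and two generic conjugates of $P$ are opposite. After a small perturbation and a conjugation we may therefore assume that $N\in C$ and $N'\in\theta_oC$. The Levi subgroup $P\cap\theta_oP$ is transitive on $C$, so we can arrange that $N=\sum E_j$ is the unit of $\g_2$. The spectral theorem, applied to $\theta_oN'$, now brings the pair into the required form.
\end{proof}

\begin{lem}\label{lem:commute}
A finite set of positive elements that are pairwise orthogonal for $b$ is contained in a conjugate of $\overline C$.
\end{lem}
\begin{proof}
We first show that orthogonal positive elements $N,N'$ commute. We may assume that $N=\sum t_jE_j$ with $t_j\ge0$. Since $b(E_j,N')\ge0$, we have $b(E_j,N')=0$ whenever $t_j>0$. So it is enough to treat $N=E_1$.

Decompose $N'$ in the first grading. Since $\g_{-2}=\mathbb{R}E_1^-$, orthogonality gives $N'_{-2}=0$. By Lemma \ref{lem:cone}, $N'_{-1}=0$ and $N'_0\in W$. We have $[E_1,N']=[E_1,N'_0]=aE_1$ for some $a\in\mathbb{R}$. The element $\Ad(e^{sE_1})N'_0=N'_0+saE_1$ lies in $W$ for every real $s$, so $a=0$.

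A commuting set of nilpotent elements generates a unipotent subgroup, so it can be conjugated into $\mathfrak{n}$. The claim now follows from Lemma \ref{lem:cone}.
\end{proof}

\subsection{The perfect cone compactification}\label{subsec:perfect}
From now on, $\D=\D_1\times\dots\times\D_d$ is a product of irreducible domains, and $\Gamma\subseteq\mathrm{Aut}(\D)^0$ is an irreducible arithmetic lattice. We assume that $\Gamma$ is \textbf{neat}: for each $g\in\Gamma$, the eigenvalues of $\Ad(g)$ generate a torsion-free group. The image in $\mathrm{Aut}(\D)^0$ of a neat subgroup of an isogenous group has this property.

If $Y=\Gamma\backslash\D$ is compact then its canonical class is ample, so we assume that it is not. Then $\g=\bigoplus_{\nu=1}^d\g^{(\nu)}$ equals $\g_{\mathbb{Q}}\otimes_{\mathbb{Q}}\mathbb{R}$, where $\g_{\mathbb{Q}}$ is an absolutely simple Lie algebra over a totally real field of degree $d$. In particular, all factors have the same genus $\gamma$, which we call the genus of $\D$.

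The notions above are applied factor by factor. An element $N=(N^{(\nu)})$ is positive if all its components are. The functions $h_N$, $\|N\|^2$, $\rho_F$ and $\log\det$ are sums over the factors, and \eqref{eq:h} and \eqref{eq:rho} remain valid. We put
$$\N=\{N\in\g:\ N\text{ is positive},\ N\ne0,\ e^N\in\Gamma\}.$$
The logarithms of unipotent integral matrices of a given size have bounded denominators, so $\N$ lies in a lattice in $\g_{\mathbb{Q}}$. By Lemma \ref{lem:pair}(i),
\begin{equation}\label{eq:finite}
\text{for each $R>0$, the sets $\{z\in\D:\ h_N(z)\le R\}$, $N\in\N$, form a locally finite family.}
\end{equation}

We recall the following from \cite[II.5, III.5--7, IV.2]{AMRT}. For each rational boundary component $F$, the set $\N\cap U_F$ consists of the nonzero points of a lattice in $\overline{C}_F$. The cones over the bounded faces of its convex hull form a $\Gamma$-admissible decomposition, and the associated toroidal compactification $\overline Y$ is the \textbf{perfect cone compactification}. Let $\ell$ be the function that is linear on each cone and equals $1$ on these faces. Then:
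\begin{enumerate}
\item[(P1)] Each $N_0\in\N\cap C_F$ is a finite sum $\sum t_NN$ with $N\in\N\cap U_F$, $t_N\ge0$ and $\sum t_N=\ell(N_0)$.
\item[(P2)] For each such $N_0$ there is a linear form $\ell_0$ on $U_F$ with $\ell_0(N_0)=\ell(N_0)$ and $\ell_0\ge1$ on $\N\cap U_F$. In particular, $\ell_0\ge0$ on $\overline C_F$ and $\ell(N_0)\ge1$.
\end{enumerate}
The reduced boundary $\Delta\subseteq\overline Y$ is the $\mathbb{Q}$-Cartier divisor defined by $\ell$. A multiple of $\ell$ is a polarization function. Hence $\overline Y$ is projective, and $-\Delta$ is relatively ample over the Baily--Borel compactification.

Let $\pi:\widetilde Y\to\overline Y$ be given by a smooth projective subdivision, with boundary divisors $D_i$ corresponding to primitive vectors $N_i$. By \cite[Proposition 3.4]{Mum}, the bundle $K_{\widetilde Y}+\sum D_i$ is the pullback of an ample line bundle on the Baily--Borel compactification. Near the points over $F$ it is generated by $\omega_F$. We write $\gamma\lambda$ for its class on any of these compactifications, and obtain
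\begin{equation}\label{eq:K}
K_{\overline Y}=\gamma\lambda-\Delta,\qquad \pi^*\Delta=\sum_i\ell(N_i)D_i,\qquad K_{\widetilde Y}=\pi^*K_{\overline Y}+\sum_i\big(\ell(N_i)-1\big)D_i.
\end{equation}
By (P2), $\overline Y$ has canonical singularities.

\section{Ample divisors on the perfect cone compactification}\label{sec:ample}

\begin{defn}
Two elements $N,N'\in\N$ are \emph{compatible} if $b(N^{(\nu)},N'^{(\nu)})=0$ for all $\nu$. A \emph{compatible set} is a finite, possibly empty, set of pairwise compatible elements of $\N$. The \textbf{depth} of $\Gamma$ is
$$\delta(\Gamma)=\inf\Big\{\sum_{\nu=1}^d\sqrt{b(N^{(\nu)},N'^{(\nu)})}:\ N,N'\in\N\text{ not compatible}\Big\}.$$
\end{defn}

We will see in \S\ref{sec:canonical} that $\delta(\Gamma)\ge2$. Lemma \ref{lem:pair}(i) and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:depth}
h_N(z)h_{N'}(z)\ge\delta(\Gamma)^2\quad\text{for all $z\in\D$, unless $N$ and $N'$ are compatible.}
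\end{equation}
Throughout this section we fix a number $0<c<\delta(\Gamma)$.

We first modify the metric along a single compatible set $A$. By Lemma \ref{lem:commute}, $A\subseteq\overline C_F$ for some boundary component $F$, which we do not need to be rational. For $t=(t_N)\in\mathbb{R}_{\ge0}^A$ put $X_t=\sum t_NN$. We call $t$ \emph{admissible} for $z\in\D$ if $e^{-iX_t}z\in\D$, that is, if $\Phi_F(z)-X_t\in C_F$. For such $t$ define
$$f_A(z,t)=\rho_F(e^{-iX_t}z)-\rho_F(z)-c\sum_{N\in A}t_N.$$
By \eqref{eq:h} and \eqref{eq:rho}, we have $f_A(z,0)=0$ and $\partial f_A/\partial t_N=h_N(e^{-iX_t}z)-c$. In particular, $f_A$ does not depend on the choice of $F$. We define
$$\psi_A(z)=\inf\{f_A(z,t):\ t\text{ admissible for }z\}.$$

\begin{lem}\label{lem:local}
Let $A$ be a compatible set.
\begin{enumerate}
\item[(i)] The infimum $\psi_A(z)$ is attained. An admissible $t$ attains it if and only if the point $w=e^{-iX_t}z$ satisfies
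\begin{equation}\label{eq:crit}
h_N(w)\ge c\quad\text{for all $N\in A$, with equality whenever $t_N>0$.}
\end{equation}
\item[(ii)] This point $w=w_A(z)$ is unique and depends continuously on $z$. It satisfies $h_N(z)\le h_N(w)$ for all $N\in A$.
\item[(iii)] The metric $\|\cdot\|^2e^{-\gamma\psi_A}$ on the canonical bundle of $\D$ has semipositive curvature.
\end{enumerate}
\end{lem}
\begin{proof}
The admissible $t$ form a convex set, which is bounded locally uniformly in $z$. The function $-\log\det$ is strictly convex on $C_F$ and tends to $\infty$ at the boundary of $C_F$. Hence, by \eqref{eq:rho}, the pairs $(z,t)$ with $f_A(z,t)\le0$ and $z$ in a given compact set form a compact set. So the infimum is attained. Condition \eqref{eq:crit} is the first-order condition for a minimum of the convex function $f_A(z,\cdot)$.

Strict convexity shows that all minimizers have the same $X_t$. Since \eqref{eq:crit} is a closed condition on $(z,t)$, uniqueness and compactness imply that $w_A$ is continuous. The inequality in (ii) follows from \eqref{eq:h}, because inversion reverses the order defined by $C_F$.

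For (iii), consider the function
$$(z,s)\longmapsto\rho_F\big(e^{-\sum s_NN}z\big)-c\sum_{N\in A}\operatorname{Im}s_N$$
on the pseudoconvex open set $\{(z,s)\in\D\times\mathbb{C}^A:\ \operatorname{Im}s_N>0,\ e^{-\sum s_NN}z\in\D\}$. The fibres of this set over $\D$ are convex tubes, and the function is plurisubharmonic and independent of $\operatorname{Re}s$. Kiselman's minimum principle \cite{Kis} states that the infimum over $s$ is then plurisubharmonic in $z$. This infimum is $\rho_F+\psi_A$.
\end{proof}

We now combine all compatible sets in the $\Gamma$-invariant function
$$\psi(z)=\inf_A\psi_A(z).$$
An infimum of plurisubharmonic functions is usually not plurisubharmonic. Here we will show that a single $A$ attains the infimum on a whole neighborhood of any given point. Consider the closed set
$$\mathcal{M}=\{w\in\D:\ h_N(w)\ge c\text{ for all }N\in\N\}.$$
For $w\in\mathcal{M}$, the set $A(w)=\{N\in\N:\ h_N(w)=c\}$ is compatible by \eqref{eq:finite} and \eqref{eq:depth}. We say that $w\in\mathcal{M}$ is a \emph{foot} of $z\in\D$ if $z=e^{iX}w$, where $X$ is a nonnegative linear combination of elements of $A(w)$. Lemma \ref{lem:local}(i) has two consequences:
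\begin{enumerate}
\item[(F1)] If $w$ is a foot of $z$, then $w=w_A(z)$ for every compatible set $A\supseteq A(w)$.
\item[(F2)] If $A$ is compatible and $w_A(z)\in\mathcal{M}$, then $w_A(z)$ is a foot of $z$.
\end{enumerate}

\begin{prop}\label{prop:foot}
Every $z\in\D$ has exactly one foot $w$, and $\psi=\psi_{A(w)}$ in a neighborhood of $z$. In particular, $\|\cdot\|^2e^{-\gamma\psi}$ is a metric of semipositive curvature on the canonical bundle of $Y$.
\end{prop}
\begin{proof}
We first prove existence. The set $S(z)=\{N\in\N:\ h_N(z)\le c\}$ is finite. By Lemma \ref{lem:local}, removing from a compatible set $A$ the elements with $h_N(w_A(z))>c$ changes neither $\psi_A(z)$ nor $w_A(z)$, and the remaining elements lie in $S(z)$. It follows that $z$ has finitely many feet. It also follows that $\psi(z)=\psi_A(z)$ for some $A$ such that $w=w_A(z)$ satisfies $h_N(w)=c$ for all $N\in A$.

Suppose that $h_{N'}(w)<c$ for some $N'\in\N$. Then $A\cup\{N'\}$ is compatible by \eqref{eq:depth}. A minimizer for $A$, extended by $t_{N'}=0$, violates \eqref{eq:crit} for this larger set. Therefore $\psi_{A\cup\{N'\}}(z)<\psi(z)$, which is absurd. Hence $w\in\mathcal{M}$, and we have shown that
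\begin{equation}\label{eq:attain}
\psi(z)=\psi_A(z)\quad\text{for some $A$ such that $w=w_A(z)$ is a foot of $z$ and $A\subseteq A(w)$.}
\end{equation}
In particular, $\mathcal{M}$ is not empty.

Next we show that the number of feet is locally constant. Let $w_1,\dots,w_k$ be the feet of $z$, and put $A_j=A(w_j)$. By \eqref{eq:finite}, there are disjoint open neighborhoods $V_j$ of $w_j$ on which $h_N>c$ for all $N\notin A_j$. If $z'$ is close to $z$, then $w_{A_j}(z')$ lies in $V_j$. It then lies in $\mathcal{M}$ by \eqref{eq:crit}, so it is a foot of $z'$ by (F2). Any foot $w'\in V_j$ of $z'$ has $A(w')\subseteq A_j$, so it equals $w_{A_j}(z')$ by (F1).

It remains to exclude a sequence $z_m\to z$ with feet $w'_m\notin\bigcup V_j$. We have $A(w'_m)\subseteq S(z_m)$ by (F1) and Lemma \ref{lem:local}(ii). By \eqref{eq:finite}, we may pass to a subsequence on which $A(w'_m)=A$ is constant. Then $w'_m=w_A(z_m)$ converges to $w_A(z)$. This point lies in $\mathcal{M}$, so it is a foot of $z$ outside $\bigcup V_j$, a contradiction.

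A point $z\in\mathcal{M}$ is its own only foot. Indeed, if $z=e^{iX}w$ with $X=\sum_{N\in A(w)}t_NN\ne0$, then the strict convexity of $-\log\det$ gives $h_X(z)<h_X(w)=c\sum t_N$, which is impossible for $z\in\mathcal{M}$. Since $\D$ is connected, every point has exactly one foot.

Finally, let $w$ be the foot of $z$ and let $z'$ be close to $z$. We have seen that the foot $w'$ of $z'$ satisfies $A(w')\subseteq A(w)$. Choose $A\subseteq A(w')$ as in \eqref{eq:attain} for $z'$. A minimizer of $f_A(z',\cdot)$, extended by zero, satisfies \eqref{eq:crit} for $A(w)$ because $w'\in\mathcal{M}$. Therefore $\psi(z')=\psi_{A(w)}(z')$. The last assertion follows from Lemma \ref{lem:local}(iii).
\end{proof}

We now determine the growth of the new metric at the boundary.

\begin{lem}\label{lem:growth}
Let $F$ be a rational boundary component and let $N_0\in\N\cap C_F$. For $z_0\in\D$ and $y\ge0$ put $z_y=e^{iyN_0}z_0$. Then
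$$(\rho_F+\psi)(z_y)\le\rho_F(z_0)-c\,\ell(N_0)\,y.$$
For fixed $z_0$ and $y\to\infty$ we also have
$$(\rho_F+\psi)(z_y)\ge-c\,\ell(N_0)\,y-O(\log y).$$
\end{lem}
\begin{proof}
Write $N_0=\sum_{N\in A}t_NN$ as in (P1). The set $A$ is compatible because the Killing form of each factor vanishes on $U_F$. The first claim is the inequality $\psi(z_y)\le f_A(z_y,yt)$.

For the second claim, we first show that there is $\varepsilon>0$ such that
\begin{equation}\label{eq:eps}
h_N(z_y)\ge\varepsilon\qquad\text{for all $y\ge1$ and all $N\in\N\setminus U_F$.}
\end{equation}
Consider the grading attached to $F$, and let $a_y\in\mathrm{Aut}(\D)^0$ act on $\g_j$ by $y^{-j/2}$. If $z_0=(u,v,\tau)$, then
$$a_yz_y=(u/y+iN_0,\ v/\sqrt y,\ \tau)$$
converges to $(iN_0,0,\tau)\in\D$. So $a_yz_y$ stays in a compact set for $y\geq 1$. By Lemma \ref{lem:pair}(i), $h_N(z_y)$ is therefore at least a constant multiple of $\|\Ad(a_y)N\|_o$. By Lemma \ref{lem:cone}(ii), an element $N\in\N\setminus U_F$ has nonzero image in $\g/(\g_1\oplus\g_2)$. These images lie in a lattice, since $\g_1\oplus\g_2$ is a rational subspace. The operator $\Ad(a_y)$ multiplies the components of degree $\le0$ by factors $\ge1$, and \eqref{eq:eps} follows.

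Now write $\psi(z_y)=f_A(z_y,t)$, where $A$ and $t$ depend on $y$. By \eqref{eq:rho} we have $\psi(z_y)\ge-c\sum_{N\in A}t_N$. We estimate this sum in two parts.

Choose $F'$ with $A\subseteq\overline C_{F'}$. Since $\Phi_{F'}(z_y)-X_t\in C_{F'}$, equation \eqref{eq:h} gives $\sum t_Nh_N(z_y)\le\operatorname{rank}\D$. Together with \eqref{eq:eps}, this yields
$$\sum_{N\in A\setminus U_F}t_N\le\varepsilon^{-1}\operatorname{rank}\D.$$
For the other part, put $X=\sum_{N\in A\cap U_F}t_NN$. Decreasing the coordinates of $t$ preserves admissibility, so $e^{-iX}z_y\in\D$. In the Siegel coordinates for $F$, this says that $\Phi_F(z_0)+yN_0-X\in C_F$. With $\ell_0$ as in (P2), we obtain
$$\sum_{N\in A\cap U_F}t_N\le\ell_0(X)\le\ell_0(\Phi_F(z_0))+\ell(N_0)\,y.$$
Hence $\psi(z_y)\ge-c\,\ell(N_0)y-O(1)$. Finally, $\rho_F(z_y)=O(\log y)$ by \eqref{eq:rho}.
\end{proof}

\begin{thm}\label{thm:ample}
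The class $\lambda-\alpha\Delta$ on the perfect cone compactification $\overline Y$ is ample for
$$0<\alpha<\frac{\delta(\Gamma)}{4\pi}.$$
\end{thm}
\begin{proof}
Put $c=4\pi\alpha$. We first show that $\xi=\lambda-\alpha\pi^*\Delta$ is nef on $\widetilde Y$. Over $Y$, Proposition \ref{prop:foot} provides a semipositive metric on $\xi$. Near a boundary point lying over $F$, its weight is
$$\varphi=\rho_F+\psi-\alpha\sum_i\ell(N_i)\log|q_i|^2,$$
where the $q_i$ are local equations of the boundary branches through that point.

Near a general point of $D_i$, the points of $Y$ are represented by $e^{(x+iy)N_i}z_0$ with $x\in\mathbb{R}$, $y>0$ and $z_0$ in a compact subset of $\D$. Here $\log|q_i|^2=-4\pi y+O(1)$. By the first part of Lemma \ref{lem:growth}, $\varphi$ is bounded above near such a point, so it extends as a plurisubharmonic function. It then extends across the remaining set of codimension at least two. We obtain a closed positive current in the class $\xi$.

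This current has no Lelong numbers on $Y$, where $\varphi$ is finite. Let $p$ be a boundary point, and let $N_0\in C_F$ be the sum of the generators of the cone whose stratum contains $p$. For a suitable $z_0\in\D$, the map $q=e^{2\pi is}\mapsto e^{sN_0}z_0$ extends to a holomorphic map from a disc to $\widetilde Y$ that sends $0$ to $p$. Along the radius $s=iy$ we have
$$\sum_i\ell(N_i)\log|q_i|^2=-4\pi\ell(N_0)y+O(1),$$
because $\ell$ is linear on the cone. The second part of Lemma \ref{lem:growth} gives $\varphi\ge-O(\log\log|q|^{-1})$ along this radius. A positive Lelong number at $p$ would force $\varphi\le a\log|q|+O(1)$ for some $a>0$. So all Lelong numbers vanish.

By a theorem of Demailly \cite[Corollary 6.4]{Dem}, the class of a closed positive $(1,1)$-current with no Lelong numbers on a projective manifold is nef. Thus $\lambda-\alpha\Delta$ is nef on $\overline Y$ for all $\alpha$ in the given interval. It is ample for small $\alpha>0$, because $-\Delta$ is relatively ample over the Baily--Borel compactification. Every class in the interval is therefore a positive combination of an ample class and a nef class.
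\end{proof}

\begin{rem}\label{rem:sharp}
The constant $4\pi=12.56\ldots$ cannot be replaced by a number less than $12$. The principal congruence subgroup of level $m\ge3$ in $\mathrm{Sp}_{2g}(\mathbb{Z})$ has depth $m$. The class $\lambda-\frac{m}{12}\Delta$ has degree zero on the modular curve that parametrizes products of a varying elliptic curve with a fixed abelian variety of dimension $g-1$. By \cite{SB}, $m/12$ is the exact threshold for these groups.
\end{rem}

\section{Canonical models of neat quotients}\label{sec:canonical}

To apply Theorem \ref{thm:ample} we need a lower bound on the depth that does not depend on $\Gamma$. It comes from the eigenvalues of a product of two unipotent elements.

\begin{lem}\label{lem:integer}
Let $N,N'\in\N$ be incompatible. The numbers $\beta_\nu=b(N^{(\nu)},N'^{(\nu)})$ are the images of a totally positive algebraic integer under the $d$ real embeddings of the ground field. Either $\max_\nu\beta_\nu>4$, or $\gamma=2$ and all $\beta_\nu$ equal $4$.
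\end{lem}
\begin{proof}
The elements $N,N'$ lie in $\g_{\mathbb{Q}}$, whose Killing form over the ground field induces the Killing form of each factor. So the $\beta_\nu$ are the images of a single element $\beta\ne0$, and they are positive by Lemma \ref{lem:pair}.

Let $g=e^Ne^{N'}\in\Gamma$. The characteristic polynomial of $\Ad(g)$ on $\g$ has integer coefficients. Fix $\nu$, take $\mu_j$ and $M_j$ as in Lemma \ref{lem:pair}(ii), and let $\zeta_j^{\pm1}$ be the eigenvalues of $M_j$, so that
$$\mu_j=2-\zeta_j-\zeta_j^{-1}.$$
The eigenvalues of $\Ad(g)$ on $\g^{(\nu)}$ are monomials in the $\zeta_j^{\pm1}$, and they include $\zeta_j^{\pm2}$. Hence the $\mu_j$ and their sum $\beta_\nu$ are algebraic integers.

Suppose that $\beta_\nu\le4$ for all $\nu$. Then $0\le\mu_j\le4$ and $|\zeta_j|=1$ in every factor. By Kronecker's theorem, all eigenvalues of $\Ad(g)$ are roots of unity, so they equal $1$ because $\Gamma$ is neat. Therefore $\zeta_j=\pm1$ and $\mu_j\in\{0,4\}$. It follows that in each factor $\beta_\nu=4$ and exactly one $\zeta_j$ equals $-1$, say $\zeta_1$. If the degree one part of the first grading of $\g^{(\nu)}$ were nonzero, then $-1$ would be an eigenvalue of $\Ad(g)$. That part vanishes only for $\g^{(\nu)}=\mathfrak{sl}_2(\mathbb{R})$, which has genus $2$.
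\end{proof}

\begin{prop}\label{prop:depth}
If $d=1$, then $\delta(\Gamma)\ge2$, and $\delta(\Gamma)\ge\sqrt5$ unless $\gamma=2$. If $d=2$, then $\delta(\Gamma)\ge\sqrt7$. If $d\ge3$, then
$$\delta(\Gamma)\ge2+(d-1)\,2^{-1/(d-1)}.$$
\end{prop}
\begin{proof}
We use Lemma \ref{lem:integer}. The case $d=1$ is immediate. If $d=2$, then $\beta_1+\beta_2$ is an integer greater than $4$ and $\beta_1\beta_2\ge1$, so $(\sqrt{\beta_1}+\sqrt{\beta_2})^2\ge7$.

In general, let $x=\max_\nu\sqrt{\beta_\nu}\ge2$. Since $\prod\beta_\nu\ge1$, the inequality of arithmetic and geometric means gives
$$\sum_\nu\sqrt{\beta_\nu}\ge x+(d-1)\,x^{-1/(d-1)}.$$
The right-hand side is increasing for $x\ge1$.
\end{proof}

\begin{thm}\label{thm:canonical}
Let $\D$ be a product of $d$ irreducible bounded symmetric domains of genus $\gamma$, and let $\Gamma\subseteq\mathrm{Aut}(\D)^0$ be a neat irreducible arithmetic lattice which is not cocompact. Suppose that
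$$\gamma+d\ge7\qquad\text{and}\qquad(\gamma,d)\ne(2,5).$$
Then the perfect cone compactification $\overline Y$ of $Y=\Gamma\backslash\D$ has canonical singularities and ample canonical class. Thus $Y$ is of general type and $\overline Y$ is its canonical model.
\end{thm}
\begin{proof}
We saw in \S\ref{subsec:perfect} that the singularities are canonical. By \eqref{eq:K} and Theorem \ref{thm:ample}, the class $K_{\overline Y}=\gamma(\lambda-\gamma^{-1}\Delta)$ is ample if $\gamma\,\delta(\Gamma)>4\pi$. The hypothesis and Proposition \ref{prop:depth} give the following lower bounds:
\[
\renewcommand\arraystretch{1.3}
\begin{array}{|c|c|c|c|c|c|}
\hline
d & 1 & 2 & 3 & 4,\ 5 & \ge6\\
\hline
\gamma & 6 & 5 & 4 & 3 & 2\\
\hline
\delta(\Gamma) & 2.23 & 2.64 & 3.41 & 4.38 & 6.35\\
\hline
\end{array}
\]
In each column the product of the two bounds is at least $12.7>4\pi$.
\end{proof}

\begin{cor}\label{cor:dim}
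Let $\Gamma$ be a neat irreducible arithmetic lattice acting on a bounded symmetric domain $\D$. If $\D$ has genus at least $6$ or dimension at least $13$, then $\Gamma\backslash\D$ is of general type. In particular, this holds for every neat arithmetic subgroup of $\mathrm{SO}^+(n,2)$ with $n\ge6$.
\end{cor}
\begin{proof}
We may assume that the quotient is not compact. If $\gamma\ge6$, then Theorem \ref{thm:canonical} applies. By Table \ref{tab}, an irreducible domain of genus $\gamma\le5$ has dimension at most $\gamma(\gamma-1)/2$. For $\gamma=5,4,3,2$, the cases excluded from the theorem have $d\le1,2,3,5$ respectively. Their dimensions are therefore at most $10,12,9,5$.
\end{proof}

\begin{rem}\label{rem:open}
For irreducible domains, the condition $\gamma\ge6$ in Theorem \ref{thm:canonical} cannot be weakened to $\gamma\ge4$. For the Siegel modular variety of degree three and full level three, the canonical class has degree zero on the curve in Remark \ref{rem:sharp}.

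There are ten irreducible domains of genus at most five. For the disc, the two-ball and the Siegel space of degree two, there are quotients that are not of general type, as recalled in the introduction. The four-ball is covered by \cite{BT1, MY}. Our argument does not decide whether all neat quotients are of general type for the six remaining groups
$$\mathrm{SU}(3,1),\quad \mathrm{SO}(4,2),\quad \mathrm{SO}(5,2),\quad \mathrm{SU}(3,2),\quad \mathrm{Sp}_6(\mathbb{R}),\quad \mathrm{Sp}_8(\mathbb{R}).$$
It does show that a counterexample must contain unipotent elements $e^N,e^{N'}$ with $5\le b(N,N')\le9$, and with $b(N,N')\in\{5,6\}$ if the genus is five.
\end{rem}

\end{document}
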